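\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rk}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Minimizing expanders and uniqueness for the harmonic map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $0$-homogeneous map of locally finite energy from $\R^n$, $n\ge3$, to any closed Riemannian manifold is the initial condition of an expanding solution of the harmonic map flow that satisfies the monotonicity formula and is smooth off a set of codimension three. These expanders minimize the weighted energy locally. They cannot branch at a positive time, and a generic smooth cone has exactly one of them. We then answer Struwe's uniqueness question for all stationary harmonic cones: the flow is unique if and only if the cone is energy minimizing. Uniqueness also holds for locally minimizing maps on any closed manifold, and it fails for some smooth cone whenever the target has conjugate points.
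\end{abstract}
\maketitle

\section{Introduction}

Let $N\subset\R^m$ be a closed Riemannian manifold with second fundamental form $A$, and let $n\ge3$. This paper is about the Cauchy problem
\begin{equation}\label{flow}
\partial_tu=\Delta u+A(u)(\nabla u,\nabla u),\qquad u|_{t=0}=u_0,
\end{equation}
mainly when $u_0$ is a \emph{cone}: $u_0(x)=\varphi(x/|x|)$ on $\R^n$, with $\varphi\in H^1(\Sp^{n-1},N)$. Cones model the singularities of harmonic maps, and they are what a self-similar blow-up leaves behind. A solution with the same scale invariance as $u_0$ has the form $u(x,t)=U(x/\sqrt t)$ and is called an expander. Its profile solves
\begin{equation}\label{exp}
\tau(U):=\Delta_fU+A(U)(\nabla U,\nabla U)=0,\qquad f:=\frac{|x|^2}{4},\quad \Delta_f:=\Delta+\frac x2\cdot\nabla .
\end{equation}
This is the Euler--Lagrange equation of
\[
E_f(U,\Omega):=\int_\Omega|\nabla U|^2\,d\mu,\qquad d\mu:=e^f dx .
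\]

Weak solutions of \eqref{flow} are not unique \cite{Cor}. Struwe \cite{Str96} asked whether uniqueness is restored by his monotonicity formula \cite{Str88}, or by Feldman's stationarity condition \cite{Fel}, which implies it. We call the solutions satisfying the latter \emph{suitable} (Definition \ref{suitable}). Equivariant counterexamples were found by Hong \cite{Hon}, by Germain and Rupflin \cite{GR}, and by Germain, Ghoul and Miura \cite{GGM}, who ask for a criterion that selects one solution.

Our starting point is the work of Deruelle \cite{Der}. Following a suggestion of Ilmanen, he compares two expanders with the same cone through the relative entropy
\begin{equation}\label{entropy}
\mathcal E(V,U):=\lim_{R\to\infty}\int_{B_R}\big(|\nabla V|^2-|\nabla U|^2\big)\,d\mu .
\end{equation}
He proves that a generic cone does not have two smooth expanders with vanishing relative entropy, and that smooth solutions regular at infinity exist and are unique when $N$ is non-positively curved. For general targets this theory presupposes a smooth expander. It leaves three questions. Does every cone have an expander? For which cones is the flow unique? Is there a preferred solution when it is not?

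Existence was known in special cases. Deruelle and Lamm \cite{DL} treat Lipschitz null-homotopic maps $\varphi$ into a hypersurface $N$, and their singular set has finite $\mathcal H^{n-2}$-measure. Geng, Wang and Yu \cite{GWY} treat small data. Li \cite{Li} treats cones with values in a regular ball or a closed hemisphere. We remove all these restrictions. Call an expander \emph{minimizing} if it minimizes $E_f$ on every ball.

\begin{theo}[Existence]\label{A}
Every $\varphi\in H^1(\Sp^{n-1},N)$ admits a minimizing expander. It defines a suitable solution of \eqref{flow}, it attains $u_0$ strongly in $H^1_{loc}$, and its profile is smooth off a closed set of dimension at most $n-3$.
\end{theo}

See Proposition \ref{issuitable} and Theorem \ref{existence}. The dimension bound is optimal.

A stationary harmonic cone is a static suitable solution. Deruelle and Lamm left open whether their expander moves in this case. Li \cite{Li} proved that there is a moving solution if the cone is not minimizing and takes values in a closed hemisphere. The next result decides the question for every target and every cone, whether or not its singularity is isolated.

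\begin{theo}[Uniqueness for harmonic cones]\label{B}
Let $u_0$ be a stationary harmonic cone. If $u_0$ is energy minimizing, the static solution is the only suitable solution coming out of it. Otherwise there is a continuum of suitable solutions.
\end{theo}

See Theorem \ref{dichotomy}. The first half does not need homogeneity.

\begin{theo}[Locally minimizing maps]\label{C}
A locally energy minimizing map from a closed manifold to $N$ has no suitable evolution other than the static one.
\end{theo}

See Theorem \ref{locmin}. For a global minimizer on a closed manifold this follows at once from the energy inequality. For local minimizers, and on $\R^n$, one has to control the flux of energy across the singular set. We do so by using $x\mapsto u(x,\psi(x))$, the restriction of the flow to a curved time slice, as a competitor for $u_0$.

Minimizing expanders also answer the third question.

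\begin{theo}[Selection and generic uniqueness]\label{D}
A minimizing expander is the only suitable continuation of any of its positive time slices. If $\varphi$ is smooth, the minimizing expanders are those of least relative entropy. For $\varphi$ in a dense $G_\delta$ subset of $C^\infty(\Sp^{n-1},N)$ there is exactly one, and it depends continuously on $\varphi$.
\end{theo}

See Theorem \ref{nobranch}, Proposition \ref{least} and Theorem \ref{generic}. In contrast with \cite{Der}, the expanders may be singular, and no moduli space is used. Finally, we prove a partial converse to Deruelle's theorem on non-positively curved targets.

\begin{theo}[Targets with conjugate points]\label{E}
If $N$ has conjugate points, then in every dimension $n\ge3$ some smooth cone has two distinct expanders.
\end{theo}

This applies to every metric on a manifold whose universal cover is not diffeomorphic to a Euclidean space, and by \cite{BI} to every non-flat metric on a torus.

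Several ideas come from earlier work. Minimizing a weighted functional on large balls is Ilmanen's method for expanders of the mean curvature flow \cite{Ilm}, and Ding \cite{Din} applied it to regular minimal cones that do not minimize area. Equivariant expanders were obtained variationally in \cite{GR}, and the expanders of \cite{Li} are local minimizers. The cut and paste argument behind generic uniqueness is modelled on Almgren and Lieb \cite{AL}. The decay rate and the trace at infinity of a difference of smooth expanders are due to Deruelle \cite{Der}. We rederive them from backward uniqueness \cite{ESS}, which L.~Wang \cite{Wan} used for shrinkers; see also Bernstein \cite{Ber} for the passage between the two drift Laplacians. We do not address the existence of suitable solutions for non-conical data, and we claim no converse to Theorem \ref{C}.

The paper is organized as follows. Section \ref{s2} contains the definitions and a Pohozaev identity, from which Section \ref{s3} deduces existence and compactness. Section \ref{s4} proves the slicing inequality and the uniqueness theorems that follow from it. Section \ref{s5} studies expanders of smooth cones near infinity, and Section \ref{s6} proves generic uniqueness. Section \ref{s7} proves Theorem \ref{E}.

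\section{A Pohozaev identity and its consequences}\label{s2}

We write $r=|x|$, $e(u)=\frac12|\nabla u|^2$ and $E(\varphi)=\int_{\Sp^{n-1}}|\nabla\varphi|^2$. The nearest point projection onto $N$ is denoted by $\pi$. Functions on $\Sp^{n-1}$ are identified with their $0$-homogeneous extensions.

\begin{defn}\label{suitable}
Let $M$ be $\R^n$ or a closed manifold, and put $\varrho=e^{-|x|}$ or $\varrho=1$ accordingly. A weak solution $u\in H^1_{loc}(M\times[0,T),N)$ of \eqref{flow} is \emph{suitable} if $(|\nabla u|^2+|\partial_tu|^2)\varrho$ is integrable on $M\times(0,T')$ for all $T'<T$, and
\begin{align}
\iint\Big(\theta|\partial_tu|^2-e(u)\partial_t\theta+\langle\nabla_{\nabla\theta}u,\partial_tu\rangle\Big)&\le\int e(u_0)\,\theta(\cdot,0),\label{lei}\\
\iint\Big(e(u)\dv X-\nabla_iX^j\langle\nabla_iu,\nabla_ju\rangle-\langle\nabla_Xu,\partial_tu\rangle\Big)&=0\label{stat}
\end{align}
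for all functions $\theta\ge0$ and all vector fields $X$ that are smooth (equivalently, Lipschitz) with compact support in $M\times[0,T)$.
\end{defn}

Some growth condition is needed on $\R^n$, as Tychonoff's example shows for $N=\Sp^1$. Let $G_s$ be the Euclidean heat kernel. Taking $\theta=(t_0-t)G_{t_0-t}(x-x_0)$ and $X=\nabla\theta$ gives Struwe's monotonicity formula. In particular, for almost every $t<t_0$,
\begin{equation}\label{mono}
(t_0-t)\int e(u(t))\,G_{t_0-t}(x-x_0)\,dx\le t_0\int e(u_0)\,G_{t_0}(x-x_0)\,dx .
\end{equation}

\begin{defn}
A map $U\in H^1_{loc}(\R^n,N)$ is an \emph{expander coming out of $\varphi$} if it solves \eqref{exp} weakly, if
\begin{equation}\label{wstat}
\int\Big(|\nabla U|^2(\dv X+\nabla f\cdot X)-2\partial_iX^j\langle\partial_iU,\partial_jU\rangle\Big)d\mu=0
\end{equation}
for all compactly supported Lipschitz vector fields $X$, and if $U(\lambda\,\cdot)\to u_0$ in $H^1_{loc}$ as $\lambda\to\infty$. It is \emph{minimizing} if on every ball it minimizes $E_f$ among $N$-valued maps with the same trace. The set of minimizing expanders coming out of $\varphi$ is denoted by $\M(\varphi)$.
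\end{defn}

Equation \eqref{wstat} expresses stationarity under variations of the domain, so it holds for minimizers. Given $U$, set
\[
a(r)=\int_{\Sp^{n-1}}|r\partial_rU(r\omega)|^2d\omega,\qquad b(r)=E(U(r\,\cdot)),\qquad W(r)=r^{n-2}e^{r^2/4}.
\]
Then $E_f(U,B_R)=\int_0^RW(a+b)\,dr/r$. Define
\[
H(r):=\frac1{W(r)}\int_0^rW'(a+b)\,d\rho\ \ge0 .
\]
The first identity below is the weak form of the Pohozaev identity in \cite[Section 4]{Der}.

\begin{lemma}\label{poho}
Let $U$ satisfy \eqref{wstat} in $B_R$, $R\le\infty$. Then, almost everywhere,
\[
H=b-a,\qquad H'=\big(2(n-2)+r^2\big)\frac ar .
\]
If moreover $H\le K$, then for $\rho<R$ and $r<r'<R$,
\begin{gather}
\int_0^R\big(2(n-2)+r^2\big)\,a\,\frac{dr}r\le K,\label{p1}\\
\int_{B_\rho}|\nabla U|^2dx\le\frac{K\rho^{n-2}}{n-2}+2\int_0^\rho a\,r^{n-3}dr\le\frac{2K\rho^{n-2}}{n-2},\label{p2}\\
\|U(r\,\cdot)-U(r'\,\cdot)\|^2_{L^2(\Sp^{n-1})}\le\frac K{2r^2}.\label{p3}
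\end{gather}
\end{lemma}

\begin{proof}
Since $rW'/W=n-2+r^2/2$, the choice $X=\eta(r)x$ in \eqref{wstat} gives
\[
\int_0^R\big(\eta\,W'(a+b)+\eta'\,W(b-a)\big)\,dr=0 .
\]
Letting $\eta$ tend to the indicator function of $[0,r]$ yields $H=b-a$. Hence $WH'=W'(a+b-H)=2W'a$. Integrating $H'$ gives \eqref{p1}, and \eqref{p2} follows from $a+b=H+2a$ and \eqref{p1}. Finally, the left-hand side of \eqref{p3} is at most
\[
\Big(\int_r^{r'}\sqrt a\,\frac{d\rho}\rho\Big)^2\le\int_r^{r'}\rho\,a\,d\rho\int_r^\infty\rho^{-3}d\rho\le\frac K{2r^2}.\qedhere
\]
\end{proof}

The initial condition can now be expressed by two inequalities that pass to limits.

\begin{prop}\label{criterion}
A weak solution $U$ of \eqref{exp} and \eqref{wstat} on $\R^n$ comes out of $\varphi$ if and only if, for all $r>0$,
\begin{equation}\label{crit}
H(r)\le E(\varphi),\qquad\|U(r\,\cdot)-\varphi\|^2_{L^2(\Sp^{n-1})}\le\frac{E(\varphi)}{2r^2}.
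\end{equation}
\end{prop}

\begin{proof}
If $U$ comes out of $\varphi$, then $\int_1^2H(\lambda r)\,dr\to E(\varphi)$. As $H$ is non-decreasing, $H\le E(\varphi)$, and the second inequality is \eqref{p3} with $r'\to\infty$.

Conversely, \eqref{crit} gives $U(\lambda\,\cdot)\to u_0$ in $L^2_{loc}$. By \eqref{p2},
\[
\int_{B_\rho}|\nabla(U(\lambda\,\cdot))|^2\le\frac{E(\varphi)\rho^{n-2}}{n-2}+2\int_0^{\lambda\rho}\Big(\frac r\lambda\Big)^{n-2}a\,\frac{dr}r .
\]
The first term on the right equals $\int_{B_\rho}|\nabla u_0|^2$. The second tends to $0$ by \eqref{p1} and dominated convergence. So the convergence is strong in $H^1_{loc}$.
\end{proof}

\begin{prop}\label{issuitable}
If $U$ is an expander coming out of $\varphi$, then $u(x,t)=U(x/\sqrt t)$ is a suitable solution with initial condition $u_0$, and equality holds in \eqref{lei}.
\end{prop}

\begin{proof}
The map $t\mapsto u(t)$ is continuous from $[0,\infty)$ to $H^1_{loc}$, and $\partial_tu=-\frac x{2t}\cdot\nabla u$. By \eqref{p2}, $\int_{B_\rho}|\nabla u(t)|^2\le C\rho^{n-2}$. By Fubini's theorem and \eqref{p1},
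\[
\int_0^\infty\!\!\int_{B_\rho}|\partial_tu|^2=\frac14\int_0^\infty a\,r^{n-1}\int_0^{\rho^2/r^2}t^{\frac n2-2}\,dt\,dr\le\frac{E(\varphi)\rho^{n-2}}{2(n-2)} .
\]
This gives the required integrability. Equation \eqref{flow} is \eqref{exp} rescaled. Replacing $X$ by $e^{-f}X$ in \eqref{wstat} and rescaling gives \eqref{stat} on each time slice.

For any map $u$, the integrand of \eqref{stat} with $X=\theta x/(2t)$ is
\begin{equation}\label{radial}
e(u)\,\frac{(n-2)\theta+x\cdot\nabla\theta}{2t}-\Big\langle\nabla_{\nabla\theta}u+\theta\,\partial_tu,\ \frac x{2t}\cdot\nabla u\Big\rangle .
\end{equation}
In our case $\int e(u(t))\theta\,dx=t^{\frac n2-1}\int e(U)\,\theta(\sqrt t\,y,t)\,dy$. Differentiating and using that \eqref{radial} has zero integral,
\[
\frac d{dt}\int e(u)\theta=\int e(u)\Big(\partial_t\theta+\frac{(n-2)\theta+x\cdot\nabla\theta}{2t}\Big)=\int\Big(e(u)\partial_t\theta-\langle\nabla_{\nabla\theta}u+\theta\,\partial_tu,\partial_tu\rangle\Big).
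\]
Integration in time gives \eqref{lei} with equality.
\end{proof}

\section{Existence and compactness of minimizing expanders}\label{s3}

The functional $E_f$ is the Dirichlet energy of the metric $e^{2f/(n-2)}dx^2$, so the theory of energy minimizing maps applies. We use two facts from it.

First, a sequence of minimizers with locally bounded energy has a subsequence converging strongly in $H^1_{loc}$ to a minimizer \cite{Luc}. Second, a minimizer whose scaled energy on a ball is small is smooth on the half ball, where $|\nabla U|^2$ is bounded by a constant times its mean over the ball. Its singular set is closed, has dimension at most $n-3$, and is discrete if $n=3$ \cite{SU82}.

\begin{theo}\label{existence}
\begin{enumerate}
\item For every $\varphi\in H^1(\Sp^{n-1},N)$ the set $\M(\varphi)$ is not empty. Its elements are smooth off a closed set of dimension at most $n-3$.
\item If $\varphi_j\to\varphi$ in $H^1$ and $U_j\in\M(\varphi_j)$, then a subsequence of $(U_j)$ converges in $H^1_{loc}$ to an element of $\M(\varphi)$.
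\end{enumerate}
\end{theo}

\begin{proof}
Since $n\ge3$, we have $u_0\in H^1(B_R,N)$. Let $U_R$ minimize $E_f(\cdot,B_R)$ among maps with the trace of $u_0$, and let $a$, $b$, $H$ be the associated functions.

We claim that $H\le E(\varphi)$. For $\lambda\ge1$, consider the competitor equal to $U_R(\lambda x)$ on $B_{R/\lambda}$ and to $u_0$ on $B_R\setminus B_{R/\lambda}$. Its energy is
\[
\int_0^RW(\rho/\lambda)(a+b)\,\frac{d\rho}\rho+E(\varphi)\int_{R/\lambda}^RW\,\frac{dr}r .
\]
The right derivative at $\lambda=1$ equals $W(R)\big(E(\varphi)-H(R)\big)$, and it is non-negative by minimality. Since $H$ is non-decreasing, the claim follows.

By \eqref{p3} with $r'\to R$, the map $U_R$ satisfies \eqref{crit} for $r<R$. By \eqref{p2}, its energy on a fixed ball is bounded independently of $R$. Hence a sequence $U_{R_j}$, $R_j\to\infty$, converges in $H^1_{loc}$ to a map $U$ which minimizes $E_f$ on every ball. The inequalities \eqref{crit} pass to the limit, so $U\in\M(\varphi)$ by Proposition \ref{criterion}.

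In (2), each $U_j$ satisfies \eqref{crit} with $\varphi_j$, and the same compactness argument applies.
\end{proof}

Together with Proposition \ref{issuitable}, this proves Theorem \ref{A}.

\section{A slicing inequality and uniqueness}\label{s4}

In this section we compare the initial condition with restrictions of the flow to graphs $t=\psi(x)+\lambda$. The flux term in the local energy inequality is exactly the cross term in the energy of such a restriction. What remains involves only the time derivative.

\begin{lemma}\label{slice}
Let $M$ be a Riemannian manifold with a smooth positive measure $\nu$. Let $v\in H^1_{loc}(M\times(-\infty,T),N)$ be equal to $v_0$ for $t\le0$, and assume that
\begin{equation}\label{lei2}
\iint\Big(\theta|\partial_tv|^2-e(v)\partial_t\theta+\langle\nabla_{\nabla\theta}v,\partial_tv\rangle\Big)d\nu\,dt\le0
\end{equation}
for all compactly supported Lipschitz $\theta\ge0$. Let $\psi\le0$ be Lipschitz on $M$ and let $0<\Lambda<T$. Suppose that $\{\psi\ge-\Lambda\}$ is a compact subset of a relatively compact open ball $B$ on which $v_0$ minimizes $\int_Be\,d\nu$. Then, for almost every $\lambda\in(0,\Lambda)$,
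\[
D(\lambda):=\iint_{t<\psi(x)+\lambda}|\partial_tv|^2\,d\nu\,dt\ \le\ \frac12\int_M|\partial_tv|^2\big(x,\psi(x)+\lambda\big)\,|\nabla\psi|^2\,d\nu .
\]
\end{lemma}

\begin{proof}
Put $v_\lambda(x)=v(x,\psi(x)+\lambda)$. The change of variables $(x,\lambda)\mapsto(x,\psi(x)+\lambda)$ is bi-Lipschitz. So for almost every $\lambda<\Lambda$ we have $v_\lambda\in H^1(B,N)$ and
\[
e(v_\lambda)=e(v)+\langle\nabla_{\nabla\psi}v,\partial_tv\rangle+\tfrac12|\partial_tv|^2|\nabla\psi|^2,
\]
with the right-hand side evaluated on the graph. Also $v_\lambda=v_0$ outside $\{\psi\ge-\Lambda\}$. Let $Q(\lambda)$ be the right-hand side of the inequality to be proved, and set
\[
F(\lambda)=\int_B\big(e(v_\lambda)-e(v_0)\big)\,d\nu-Q(\lambda).
\]

Choose $\chi\in C_c^\infty(B,[0,1])$ equal to $1$ on $\{\psi\ge-\Lambda\}$. Use $\theta=\chi(x)\,\eta(t-\psi(x))$ in \eqref{lei2}, where $0\le\eta\in C_c^\infty(-\infty,\Lambda)$. On the support of $\theta$, the derivative $\partial_tv$ vanishes outside $\{\psi>-\Lambda\}$, so $\nabla\chi$ does not contribute. Since $\int\eta'=0$, we obtain
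\[
\int(\eta D'-\eta'F)\,d\lambda\le0 .
\]
Thus $F+D$ is non-increasing in the sense of distributions. It vanishes for $\lambda<0$, so $F+D\le0$ almost everywhere. By minimality $F\ge-Q$, and therefore $D\le Q$.
\end{proof}

\begin{theo}\label{locmin}
Let $M$ be $\R^n$ or a closed manifold. Suppose that $u_0$ is energy minimizing on all balls of some fixed radius. Then every suitable solution with initial condition $u_0$ is static.
\end{theo}

On a closed manifold the hypothesis holds for every locally minimizing map, by compactness. So this proves Theorem \ref{C}.

\begin{proof}
Extend $u$ by $u_0$ to negative times. Then \eqref{lei} becomes \eqref{lei2}, with $\nu$ the Riemannian measure. Choose $r_0\le1$ such that $3r_0$ is less than the injectivity radius and $u_0$ minimizes on all balls of radius $3r_0$. For $y\in M$ and $\eps>0$, apply Lemma \ref{slice} with
\[
\psi(x)=-\eps\,(d(x,y)-r_0)_+,\qquad\Lambda<\min\{T,\eps r_0\}.
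\]
For almost every $\lambda\in(0,\Lambda)$ it gives
\[
\int_0^\lambda\!\!\int_{B(y,r_0)}|\partial_tu|^2\le\frac{\eps^2}2\int_{r_0<d(x,y)<2r_0}|\partial_tu|^2\big(x,\lambda-\eps(d(x,y)-r_0)\big)\,dx .
\]

Put $I(\lambda)=\int_0^\lambda\int_M|\partial_tu|^2\varrho$, which is finite. Multiply the inequality by $\varrho(y)$ and integrate over $\lambda\in(0,\Lambda)$ and $y\in M$. The left-hand side is at least $c\int_0^\Lambda I$. On the right, integrate first in $y$, in polar coordinates centred at $x$. The radial integral is an integral over times less than $\lambda$, with Jacobian $1/\eps$. Hence
\[
c\int_0^\Lambda I\le C\eps\int_0^\Lambda I,
\]
where $c,C>0$ depend only on $M$ and $r_0$. Fixing $\eps<c/C$, we find $u=u_0$ for $t<\min\{T,\eps r_0\}$. As \eqref{lei2} is invariant under time translations, the argument can be repeated until $T$ is reached.
\end{proof}

The same lemma, in self-similar variables, shows that a minimizing expander cannot branch, even though it may have moving singularities.

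\begin{theo}\label{nobranch}
Let $U$ be a minimizing expander, and let $v$ be a suitable solution on $\R^n\times[0,T)$ with initial condition $U$. Then $v(x,t)=U(x/\sqrt{1+t})$.
\end{theo}

\begin{proof}
Set $u(x,t)=U(x/\sqrt t)$ for $t\le1$ and $u(x,t)=v(x,t-1)$ for $t\ge1$. By Proposition \ref{issuitable}, $u$ is suitable. Let $\tilde u(y,s)=u(e^{s/2}y,e^s)$, so that $\tilde u=U$ for $s\le0$.

Given a compactly supported Lipschitz function $\vartheta(y,s)\ge0$, take
\[
\theta(x,t)=t^{1-\frac n2}(\vartheta e^f)(x/\sqrt t,\log t),\qquad X=\frac{\theta x}{2t}.
\]
Subtract \eqref{stat} from \eqref{lei}. By \eqref{radial}, with $Z=\partial_tu+\frac x{2t}\cdot\nabla u=t^{-1}\partial_s\tilde u$,
\[
\iint\Big(\langle\nabla_{\nabla\theta}u+\theta\,\partial_tu,Z\rangle-e(u)\Big[\partial_t\theta+\frac{(n-2)\theta+x\cdot\nabla\theta}{2t}\Big]\Big)dx\,dt\le0 .
\]
The square bracket equals $t^{-n/2}e^f\partial_s\vartheta$, and
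\[
\nabla_{\nabla\theta}u+\theta\,\partial_tu=t^{-n/2}e^f\big(\nabla_{\nabla\vartheta}\tilde u+\vartheta\,\partial_s\tilde u\big).
\]
Since $e(u)=e(\tilde u)/t$ and $dx\,dt=t^{1+n/2}dy\,ds$, this is \eqref{lei2} for $\tilde u$, with $\nu=\mu$.

Let $0<\Lambda<\min\{1,\log(1+T)\}$ and apply Lemma \ref{slice} with $\psi=-\eps|y|$. It gives $D\le\frac{\eps^2}2D'$ almost everywhere on $(0,\Lambda)$. The integral defining $D(\Lambda)$ is over $|y|<\Lambda/\eps$, so the growth condition in Definition \ref{suitable} yields
\[
D(\Lambda/2)\le e^{-\Lambda/\eps^2}D(\Lambda)\le C\exp\Big(-\frac\Lambda{\eps^2}+\frac{\Lambda^2}{4\eps^2}+\frac C\eps\Big).
\]
Letting $\eps\to0$ shows that $\partial_s\tilde u=0$ for $s<\Lambda/2$. The same argument applies starting from any time up to which $\tilde u=U$. Hence $\tilde u=U$ throughout.
\end{proof}

\begin{theo}\label{dichotomy}
For a stationary harmonic cone $u_0=\varphi(x/|x|)$ the following are equivalent:
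\begin{enumerate}
\item $u_0$ is energy minimizing on every ball;
\item the static solution is the only suitable solution with initial condition $u_0$;
\item $u_0$ is the only expander coming out of $\varphi$.
\end{enumerate}
If they fail, there is a continuum of suitable solutions, all satisfying \eqref{lei} with equality.
\end{theo}

\begin{proof}
Theorem \ref{locmin} shows that (1) implies (2), and Proposition \ref{issuitable} shows that (2) implies (3).

Assume (3). Then $u_0\in\M(\varphi)$ by Theorem \ref{existence}. Let $v$ have the trace of $u_0$ on $\partial B_R$. Comparing $u_0$ with $v(\cdot/\lambda)$ on $B_{\lambda R}$ gives
\[
\int_{B_R}|\nabla u_0|^2e^{\lambda^2f}dx\le\int_{B_R}|\nabla v|^2e^{\lambda^2f}dx .
\]
Letting $\lambda\to0$ proves (1).

If (3) fails, let $U\ne u_0$ be an expander coming out of $\varphi$. As in \cite{Cor}, delay it: for $\sigma\ge0$, let $u^\sigma=u_0$ for $t\le\sigma$ and $u^\sigma=U(x/\sqrt{t-\sigma})$ for $t>\sigma$. These solutions are distinct. They are suitable, with equality in \eqref{lei}, by the stationarity of $u_0$ and Proposition \ref{issuitable}.
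\end{proof}

\begin{rk}
By \cite{BCL}, the non-constant minimizing cones from $\R^3$ to $\Sp^2$ are the maps $Ox/|x|$ with $O$ orthogonal. These are therefore the only non-constant stationary cones from $\R^3$ to $\Sp^2$ with a unique flow. By \cite{JK}, the flow out of the equator map $\R^n\to\Sp^n$ is unique exactly when $n\ge7$, with no symmetry assumed on the solution. Finally, the map $(x',x'')\mapsto x'/|x'|$ on $\R^3\times\R^{n-3}$ is minimizing, hence is its own only expander. So the bound $n-3$ in Theorem \ref{A} cannot be lowered.
\end{rk}

\section{Asymptotic estimates and the relative entropy}\label{s5}

In this section and the next, $\varphi$ is smooth. We put
\[
g(r):=r^{-n}e^{-r^2/4}.
\]

\begin{prop}\label{infinity}
Let $\mathcal K\subset C^\infty(\Sp^{n-1},N)$ be bounded in every $C^k$. There are constants $R_0$ and $C_{k,l}$ such that, for $\varphi\in\mathcal K$ and $U\in\M(\varphi)$, the flow $u(x,t)=U(x/\sqrt t)$ is smooth on
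\[
\Omega=\{(x,t):x\ne0,\ 0\le t\le|x|^2/R_0^2\},
\]
and $|\nabla^k\partial_t^lu|\le C_{k,l}|x|^{-k-2l}$ there. In particular, for $r\ge R_0$,
\begin{equation}\label{decay}
|\nabla^kU|\le C_{k,0}\,r^{-k},\qquad|U-u_0|+|r\partial_rU|\le Cr^{-2}.
\end{equation}
\end{prop}

\begin{proof}
By continuity in time, \eqref{mono} holds for every $t<t_0$. Take $t_0=t+\rho^2$ and use $e(u_0)\le C|x|^{-2}$. For $t,\rho\in(0,1]$ and $|x_0|\ge1$ we get
\begin{equation}\label{small}
\rho^{2-n}\int_{B_\rho(x_0)}|\nabla u(t)|^2\le C|x_0|^{-2}.
\end{equation}

Choose $t=1$ and $\rho=1/|x_0|$. After rescaling $B_\rho(x_0)$ to the unit ball, $f-f(x_0)$ is bounded in every $C^k$, uniformly in $x_0$. The small energy estimate for minimizers therefore shows that, for large $|x_0|$, the map $U$ is smooth near $x_0$ and $|\nabla U|^2(x_0)\le C\rho^{-2}|x_0|^{-2}=C$.

Bochner's formula now gives $(\partial_t-\Delta)e(u)\le Ce(u)^2\le Ce(u)$ on $B_1(x_0)\times[\frac12,1]$ for large $|x_0|$. The parabolic mean value inequality and \eqref{small} with $\rho=1$ improve the bound to $|\nabla U|(x_0)\le C/|x_0|$.

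By scaling, $\nabla u$ is bounded on $\{\frac12<|x|<2\}\times(0,t_1)$ for a uniform $t_1>0$. So $\partial_tu-\Delta u$ is bounded there, and the initial condition is smooth. The $L^p$ and Schauder estimates up to the initial time bound all derivatives of $u$ near $\Sp^{n-1}\times[0,t_1/2]$. The statement follows by scaling, and \eqref{decay} follows from $r\partial_rU=-2\partial_tu(\cdot,1)$.
\end{proof}

The next lemma is a version, with a source term, of the decay estimate in \cite[Section 2]{Der}.

\begin{lemma}\label{compare}
Given $C_0$, the following holds for all large $R_0$. Let $V,Y:\{r\ge R_0\}\to N$ be smooth, with
\[
|\nabla V|,|\nabla Y|\le C_0/r,\qquad\tau(V)=0,\qquad|\tau(Y)|\le\eps r^{-2},
\]
and suppose $|V-Y|\to0$ uniformly at infinity. Put $\delta=\max_{r=R_0}|V-Y|$. Then for $r\ge R_0+1$,
\[
|V-Y|+r^{-1}|\nabla(V-Y)|\le C\big(\eps r^{-2}+\delta g\big),\qquad C=C(n,N,C_0,R_0).
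\]
\end{lemma}

\begin{proof}
For $p,q\in N$, the component of $p-q$ normal to $N$ at $p$ is $O(|p-q|^2)$, and $A$ is normal valued. Hence $d=|V-Y|$ satisfies, where it is positive,
\[
Ld\ge-\eps r^{-2},\qquad L:=\Delta_f+C_1r^{-2},\qquad C_1=C_1(N,C_0).
\]
A direct computation gives
\[
\Delta_fr^{-2}=-r^{-2}+(8-2n)r^{-4},\qquad\Delta_fg=2n\,r^{-2}g,\qquad\Delta_f(r^{-2}g)\ge r^{-2}g .
\]
Let $K=2n+2C_1+1$, $\beta_0=1+Kr^{-2}$ and $\beta=(1-Kr^{-2})g$. If $R_0$ is large, then on $\{r\ge R_0\}$
\[
Lr^{-2}\le-\tfrac12r^{-2},\qquad L\beta_0<0,\qquad L\beta\le0,\qquad\beta\ge g/2 .
\]

Put $\Psi=2\eps r^{-2}+2\delta\beta/g(R_0)$. The quotient $(d-\Psi)/\beta_0$ is non-positive at $r=R_0$ and tends to $0$ at infinity. It cannot have a positive interior maximum, because $L(d-\Psi)\ge0$ where $d>0$, while $L\beta_0<0$. So $d\le\Psi$.

Finally, $|\Delta(V-Y)|\le Cr|\nabla(V-Y)|+Cd+\eps r^{-2}$. The gradient bound follows from the interior estimate on balls of radius $1/r$, on which $g$ varies by a bounded factor.
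\end{proof}

\begin{prop}\label{least}
Let $U\in\M(\varphi)$. Let $V$ be any expander coming out of $\varphi$ which, outside some ball, is smooth with $|\nabla V|\le C/r$. If $V$ is minimizing, then $\mathcal E(V,U)=0$. Otherwise the lower limit of the integrals in \eqref{entropy} is positive.
\end{prop}

\begin{proof}
The difference $\xi=V-U$ tends to $0$ uniformly at infinity, by \eqref{crit} and the gradient bounds. So $|\xi|+r^{-1}|\nabla\xi|\le Cg$ for large $r$, by Lemma \ref{compare}.

Let $V'$ agree with $V$ outside a compact set, and let $R$ be large. Join $V'|_{B_R}$ to $U$ by $\pi(U+\chi\xi)$ on the shell $R\le r\le R+1/R$, where $\chi$ decreases linearly from $1$ to $0$. On this shell the squared gradient differs from $|\nabla U|^2$ by $O(g(R))$, and the shell has $\mu$-measure $O(R^{-2}/g(R))$. The minimality of $U$ gives
\[
E_f(V',B_R)-E_f(U,B_R)\ge-CR^{-2}.
\]
If $V$ is minimizing, take $V'=V$ and then exchange the roles of $U$ and $V$. If it is not, take a map $V'$ with less energy than $V$.
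\end{proof}

\section{Unique continuation and generic uniqueness}\label{s6}

We use the backward uniqueness theorem of Escauriaza, Seregin and \v Sver\'ak \cite[Section 5]{ESS} in the following form. Let $w$ be a smooth bounded vector-valued function on $P\times[0,1]$, where $P$ is a closed half-space. If $|\partial_tw+\Delta w|\le C(|w|+|\nabla w|)$ and $w(\cdot,0)=0$, then $w\equiv0$.

\begin{theo}[Trace at infinity]\label{trace}
Let $U_1,U_2\in\M(\varphi)$ and $\xi=U_2-U_1$. There is a smooth vector field $\kappa$ on $\Sp^{n-1}$, tangent to $N$ along $\varphi$, such that as $r\to\infty$
\begin{equation}\label{asym}
\xi=g\,\big(\kappa+O(r^{-2})\big),\qquad\nabla\xi=-\frac r2\,g\,\big(\kappa\otimes dr+O(r^{-2})\big).
\end{equation}
If $\kappa\equiv0$, then $U_1=U_2$.
\end{theo}

\begin{proof}
Let $u_1,u_2$ be the associated flows, and extend $A$ smoothly to $\R^m$ as a field of symmetric bilinear maps. On the region $\Omega$ of Proposition \ref{infinity}, define the matrices
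\begin{gather*}
\mathsf a=-\int_0^1DA\big(u_1+s(u_2-u_1)\big)(\,\cdot\,)(\nabla u_2,\nabla u_2)\,ds,\\
\mathsf b_k=-A(u_1)\big(\partial_k(u_1+u_2),\,\cdot\,\big),\qquad\mathsf c=-A(u_1)\big(\partial_t(u_1+u_2),\,\cdot\,\big).
\end{gather*}
They are smooth up to $t=0$, and bounded on the part of $\Omega$ where $|x|\ge1$. Self-similarity gives $\mathsf c=-\sum_kx_k\mathsf b_k/(2t)$. With the coefficients taken at $t=1$, we have $\Delta_f\xi=\mathsf a\xi+\mathsf b_k\partial_k\xi$.

Consider the Appell-type transform
\[
w(x,t)=t^{-n/2}e^{|x|^2/4t}\,\xi(x/\sqrt t).
\]
From $e^f\Delta_f\xi=(\Delta-\frac x2\cdot\nabla-\frac n2)(e^f\xi)$ we obtain
\[
\partial_tw+\Delta w=(\mathsf a+\mathsf c)w+\mathsf b_k\partial_kw .
\]
After enlarging $R_0$, Lemma \ref{compare} with $\eps=0$ gives $|w|\le C|x|^{-n}$ on $\Omega\cap\{t>0\}$. In the reversed time $-t$ this is a parabolic system with smooth coefficients, and $t=0$ is the final time. Interior estimates therefore extend $w$ smoothly to $t=0$, $x\ne0$.

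Put $\kappa=w(\cdot,0)|_{\Sp^{n-1}}$. Then \eqref{asym} follows from $\xi(r\omega)=g(r)\,w(\omega,r^{-2})$. The field $\kappa$ is tangent because the normal part of $\xi$ is $O(|\xi|^2)$.

If $\kappa\equiv0$, then $w(\cdot,0)=0$ by homogeneity. Backward uniqueness on the half-spaces $\{x\cdot\omega\ge2R_0\}$, $\omega\in\Sp^{n-1}$, shows that $\xi=0$ outside $B_{2R_0}$. The open set where $U_1$ and $U_2$ are both smooth is connected, since its complement has dimension at most $n-3$. On it, $|\Delta\xi|$ is locally bounded by a multiple of $|\xi|+|\nabla\xi|$. Aronszajn's theorem \cite{Aro} gives $\xi\equiv0$.
\end{proof}

We now show that a small change of the cone in the direction $\kappa$ rules out all minimizers near $U_1$. Such a minimizer would cross $U_2$ near a large sphere, and exchanging the two along that sphere would save energy.

\begin{prop}\label{exchange}
Let $U_1\ne U_2$ belong to $\M(\varphi)$. There are maps $\varphi_j\to\varphi$ in $C^\infty$ such that no sequence $V_j\in\M(\varphi_j)$ converges to $U_1$ in $H^1_{loc}$.
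\end{prop}

\begin{proof}
Let $\kappa\not\equiv0$ be given by Theorem \ref{trace}. Choose $R_j\to\infty$ and set
\[
\eps_j=g(R_j),\qquad\varphi_j=\pi(\varphi+\eps_j\kappa).
\]
Suppose that $V_j\in\M(\varphi_j)$ converges to $U_1$. Fix a large $R_0$ for which Proposition \ref{infinity} and Lemma \ref{compare} apply to all these maps.

\smallskip
\emph{Step 1: $V_j$ crosses $U_2$.} On $\{r\ge R_0\}$ let $Y_j=\pi(U_1+\varphi_j-\varphi)$. By \eqref{decay} and the homogeneity of $\varphi_j-\varphi$,
\[
|\nabla^k(Y_j-U_1)|\le C\eps_jr^{-k}\quad(k\le2),\qquad|r\partial_r(Y_j-U_1)|\le C\eps_jr^{-2}.
\]
Hence $|\tau(Y_j)|\le C\eps_jr^{-2}$. Both $Y_j$ and $V_j$ tend to $\varphi_j$ at infinity. Moreover $\delta_j=\max_{r=R_0}|V_j-Y_j|$ tends to $0$, by the uniform gradient bounds. Lemma \ref{compare} gives
\[
|V_j-Y_j|+r^{-1}|\nabla(V_j-Y_j)|\le C(\eps_jr^{-2}+\delta_jg).
\]

Let $S_j$ be the shell on which $\rho:=R_j(r-R_j)$ lies in $[-1,1]$. Uniformly on $S_j$,
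\[
g=\eps_j\big(e^{-\rho/2}+o(1)\big),\qquad Y_j-U_1=\eps_j\big(\kappa+o(1)\big).
\]
Write $D_j:=V_j-U_2=(V_j-Y_j)+(Y_j-U_1)-\xi$ and $h(\rho)=1-e^{-\rho/2}$. Using \eqref{asym}, we find on $S_j$
\[
D_j=\eps_j\big(h\kappa+o(1)\big),\qquad\nabla D_j=\eps_jR_j\big(h'\kappa\otimes dr+o(1)\big).
\]

\smallskip
\emph{Step 2: two competitors.} Since $h(-1)<0<h(1)$, the number $\lambda=h(1)/(h(1)-h(-1))$ lies in $(0,1)$. On $S_j$ define
\[
P_j=\eps_j\lambda\big(h-h(-1)\big)\kappa+\frac{1+\rho}2\big(D_j-\eps_jh\kappa\big),\qquad P_j'=D_j-P_j .
\]
Then $P_j=0$ on the inner boundary and $P_j'=0$ on the outer boundary. Both are $O(\eps_j)$, and
\[
\nabla P_j=\eps_jR_j\big(\lambda h'\kappa\otimes dr+o(1)\big),\qquad\nabla P_j'=\eps_jR_j\big((1-\lambda)h'\kappa\otimes dr+o(1)\big).
\]

The map equal to $U_2$ on the ball enclosed by $S_j$, and to $\pi(U_2+P_j)$ on $S_j$, is a competitor for $V_j$. The map equal to $V_j$ on that ball, and to $\pi(U_2+P_j')$ on $S_j$, is a competitor for $U_2$. Add the two minimality inequalities. The contributions of the enclosed ball cancel. With $\mathcal F(P)=E_f(\pi(U_2+P),S_j)$, we obtain
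\begin{equation}\label{second}
0\ge\mathcal F(P_j+P_j')-\mathcal F(P_j)-\mathcal F(P_j')+\mathcal F(0)=\int_0^1\!\!\int_0^1D^2\mathcal F(sP_j+s'P_j')[P_j,P_j']\,ds\,ds' .
\end{equation}

\smallskip
\emph{Step 3: the sign of the second derivative.} The integrand of $\mathcal F(P)$ is $|D\pi(y)q|^2$, where $y=U_2+P$ and $q=\nabla y$. At the points $P=sP_j+s'P_j'$ we have $|q|\le C/R_j$ and $D\pi(y)\kappa=\kappa+o(1)$. The second derivative of the integrand in the directions $P_j$, $P_j'$ is
\[
2\big\langle D\pi(y)\nabla P_j,D\pi(y)\nabla P_j'\big\rangle+O\Big(|q|\big(|P_j||\nabla P_j'|+|P_j'||\nabla P_j|\big)+|q|^2|P_j||P_j'|\Big).
\]
The error term is $O(\eps_j^2)$. So the whole expression equals
\[
2\eps_j^2R_j^2\big(\lambda(1-\lambda)(h')^2|\kappa|^2+o(1)\big),
\]
uniformly on $S_j$ and in $s,s'$. Also $d\mu=R_j^{n-2}e^{R_j^2/4}(e^{\rho/2}+o(1))\,d\rho\,d\omega$ on $S_j$. Since $\kappa\not\equiv0$, the right-hand side of \eqref{second} is positive for large $j$, which is a contradiction.
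\end{proof}

\begin{theo}[Generic uniqueness]\label{generic}
The set $\mathcal G$ of maps $\varphi$ for which $\M(\varphi)$ has exactly one element is a dense $G_\delta$ in $C^\infty(\Sp^{n-1},N)$. If $n=3$, the corresponding set is also a dense $G_\delta$ in $H^1(\Sp^2,N)$. If $\M(\varphi)=\{U\}$, $\varphi_j\to\varphi$ in $H^1$ and $U_j\in\M(\varphi_j)$, then $U_j\to U$ in $H^1_{loc}$.
\end{theo}

\begin{proof}
By Theorem \ref{existence}, $\M$ is an upper semicontinuous map into the non-empty compact subsets of the metric space $H^1_{loc}(\R^n,N)$. This gives the last assertion. It also shows that the diameter of $\M(\varphi)$ is upper semicontinuous, so $\mathcal G$ is a $G_\delta$ in either topology.

By Fort's theorem \cite{For}, an upper semicontinuous map into the non-empty compact subsets of a metric space is lower semicontinuous at every point of a residual set. Proposition \ref{exchange} says that $\M$ is not lower semicontinuous at any smooth $\varphi\notin\mathcal G$. So $\mathcal G$ is residual in the Baire space $C^\infty(\Sp^{n-1},N)$, hence dense. For $n=3$, smooth maps are dense in $H^1(\Sp^2,N)$ \cite{SU83}.
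\end{proof}

\begin{rk}
Genericity cannot be dropped. Let $\varphi:\Sp^2\to\Sp^3$ be the inclusion of the equator. Every $U\in\M(\varphi)$ is smooth by \cite{SU84}, so for degree reasons its image is not contained in the equator. Its reflection across the equator is then a second element of $\M(\varphi)$.
\end{rk}

\section{Targets with conjugate points}\label{s7}

By Theorem \ref{existence}, any unstable expander is accompanied by a second one. It therefore suffices to produce an unstable expander, and we find one along a geodesic.

\begin{proof}[Proof of Theorem \ref{E}]
Let $\gamma:\R\to N$ be a unit speed geodesic with a pair of conjugate points. There is a compactly supported smooth vector field $J$ along $\gamma$ with negative index form:
\[
\int_\R i(s)\,ds<0,\qquad i:=|J'|^2-\langle R(J,\dot\gamma)\dot\gamma,J\rangle .
\]

Let $\Phi=G_1*(x_1/|x|)$. Then $\Delta_f\Phi=0$ and $\Phi(0)=0$. Also $\partial_1\Phi>0$ everywhere, because $\partial_1(x_1/|x|)\ge0$. For $L>0$, the map $U_L=\gamma(L\Phi)$ is a smooth expander coming out of the smooth map $\varphi_L(\omega)=\gamma(L\omega_1)$.

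Fix $\chi\in C_c^\infty(\R^n)$ with $\chi(0)=1$, and let $\zeta=\chi\,J(L\Phi)$. Since $\nabla\Phi\ne0$, the support of $\zeta$ has measure $O(1/L)$. Half the second variation of $E_f$ at $U_L$ in the direction $\zeta$ is therefore
\[
\int\Big(|\nabla\zeta|^2-\sum_k\langle R(\zeta,\partial_kU_L)\partial_kU_L,\zeta\rangle\Big)d\mu=L^2\int\chi^2|\nabla\Phi|^2\,i(L\Phi)\,d\mu+O(1).
\]
The function $p(s)=\int_{\{\Phi=s\}}\chi^2|\nabla\Phi|e^f\,d\mathcal H^{n-1}$ is continuous, with $p(0)>0$. By the coarea formula the right-hand side equals
\[
L\int_\R i(s)\,p(s/L)\,ds+O(1)=L\,p(0)\int_\R i(s)\,ds+o(L).
\]
This is negative for large $L$, so $U_L\notin\M(\varphi_L)$. Any element of $\M(\varphi_L)$ is a second expander coming out of $\varphi_L$.
\end{proof}

\end{document}
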